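\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\length}{length}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
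\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\bp}{\mathbf{p}}

\title{Smoothing Gorenstein canonical Fano $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a Fano $3$-fold with Gorenstein canonical singularities and free anticanonical system. The singularities need not be isolated, toric or complete intersections. We prove that, if the singular locus contains no curve of anticanonical degree one, then $X$ is smoothable if and only if each of its singularities is smoothable. Moreover, the local smoothing components can be prescribed independently. The hypothesis on curves of degree one cannot be dropped.
\end{abstract}

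\maketitle

\section{Introduction}

\subsection{The problem and its context}

When is a singular Fano $3$-fold smoothable? Each of its singularities must be smoothable, and the question is what else is needed. For log del Pezzo surfaces nothing else is needed~\cite{HP}. Namikawa~\cite{Nam} proved that Gorenstein terminal Fano $3$-folds are always smoothable. Extensions to other isolated complete intersection singularities are due to Friedman--Laza~\cite{FL} and Tenie~\cite{Ten}.

Most degenerations that occur in mirror symmetry and in moduli theory are worse. They are singular along curves, and at special points of these curves the local deformation space is infinite-dimensional, obstructed and reducible. Petracci~\cite{Pet} showed that local smoothability is then not enough. In the toric case, Corti, Hacking and Petracci~\cite{CHP} construct a smoothing from Minkowski decompositions of the facets of a reflexive polytope. Their only global requirement is a matching condition on the \emph{dull} edges, which correspond to curves of anticanonical degree one.

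We show that the special role of these curves has nothing to do with toric geometry, or with the way in which the local smoothings are produced.

\subsection{The main theorem}

\begin{dfn}
A \emph{line} on a Gorenstein Fano $3$-fold $X$ is an irreducible curve $C$ with $-K_X\cdot C=1$. We call $X$ \emph{locally smoothable} if, for all $p\in X$, the germ $(X,p)$ has a flat deformation with smooth general fibre. No compatibility between different points is required.
\end{dfn}

\begin{thm}\label{thm:main}
Let $X$ be a complex Fano $3$-fold with Gorenstein canonical singularities such that $|-K_X|$ is base point free. Assume that $\Sing X$ contains no line. Then $X$ is smoothable if and only if it is locally smoothable.
\end{thm}

Theorem~\ref{thm:precise} is a more precise statement, in which one smoothing component is prescribed at every special point.

\begin{cor}\label{cor:main}
\begin{enumerate}[(1)]
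\item Let $X$ be a Gorenstein canonical Fano $3$-fold with $|-K_X|$ free. If $-K_X$ is divisible in $\operatorname{Pic}X$, or if $\Sing X$ is finite, then $X$ is smoothable if and only if it is locally smoothable.
\item Let $P$ be a $3$-dimensional reflexive polytope all of whose dull edges have length one. The toric Fano $3$-fold $X_P$ is smoothable if and only if the affine toric $3$-fold of every facet of $P$ is smoothable.
\end{enumerate}
\end{cor}

Part (2) allows arbitrary local smoothings, including those that do not come from Minkowski decompositions; see~\cite{CFP} for their conjectural description. It follows from the theorem because the singular curves of $X_P$ correspond to the edges of length at least two.

\begin{rem}\label{rem:limits}
\begin{enumerate}[(1)]
\item Lines must be excluded, as the following example of the type studied in~\cite{Pet} shows. The anticanonical model $X$ of $\PP_{\PP^1\times\PP^1}(\cO\oplus\cO(1,2))$ is singular exactly along a line, where it is locally the product of an $A_1$ point and a curve. So $X$ is locally smoothable. But $\cT^1_X=\cO_{\PP^1}(-2)$, so all deformations of $X$ are locally trivial.
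\item We do not obtain a general matching condition along lines. Thus Theorem~\ref{thm:main} does not recover~\cite{CHP} for polytopes with long dull edges.
\item Freeness of $|-K_X|$ enters in an essential way only in Lemma~\ref{lem:weight}. It is automatic for toric $X$.
\end{enumerate}
\end{rem}

\subsection{Ideas of the proof}

We never glue local smoothings. We consider the locus $W$ of locally smoothable $3$-folds in the Hilbert scheme, and estimate its dimension in two ways at a general point $X$.

A local smoothing determines a subsheaf $\Lambda$ of the normal sheaf, consisting of the normal vectors that extend along it. We prove that $\dim W\geq\chi(\Lambda)$. On the other hand, $W$ is equisingular at a general point. This gives $\dim W\leq\chi(\cK)$ for a subsheaf $\cK\subset\Lambda$ defined by logarithmic $2$-forms. It remains to see that $\chi(\Lambda/\cK)>0$ when $X$ is singular.

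A singular curve contributes a Riemann--Roch term, which is positive unless the curve is a line. There are two difficulties: to show that the special points on the curve contribute nonnegatively, and that an isolated point contributes positively. In both cases we degenerate the local deformation space, and use logarithmic forms to produce vector fields tangent to the limit.

Several ingredients have a history. Logarithmic $2$-forms were used for smoothing by Namikawa--Steenbrink~\cite{NS}, Namikawa~\cite{Nam} and Gross~\cite{Gro}. For isolated singularities the module $\Lambda$ comes from Wahl~\cite{Wah} and Greuel--Looijenga~\cite{GL}. The transfer of deformations along a link goes back to Buchweitz~\cite{Buc}. The description of deformations of a curve of Du Val singularities by Cartan-valued $1$-forms appears, for Calabi--Yau $3$-folds, in Szendr\H{o}i~\cite{Sze}.

\subsection{Plan of the paper}

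Section~\ref{sec:dim} proves the lower bound for $\dim W$. Section~\ref{sec:log} proves the upper bound and two auxiliary lemmas. Section~\ref{sec:curves} treats curves and Section~\ref{sec:points} treats isolated points. The proof is completed in Section~\ref{sec:proof}.

\subsection{Notation and conventions}

Germs are henselian, and $\Delta$ is the germ of a line with coordinate $t$. By Artin approximation, smoothability of a germ means the same in the analytic category. Isolated singularities have algebraic miniversal deformations~\cite{Elk}.

We write $L=-K_X$, and embed $X\subset\PP$ by a multiple of $L$. Then $H^i(T_\PP|_X)=0$ for $i>0$. The normal sheaf is $N_X$. Normal vectors induced by ambient vector fields are called \emph{trivial}, and $\cT^1_X$ is the quotient of $N_X$ by these.

Outside a finite set, $X$ is smooth or locally the product of a Du Val point and a curve~\cite{Rei}. We denote by $\Sigma$ any such finite set.

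For an embedded deformation $\cX\subset\bA^n\times\Delta$ of a germ $(X,p)$ we put
\[
\Lambda_\cX=N_\cX/tN_\cX\subset N_X
\]
It equals $N_X$ away from $p$, where $X$ is a local complete intersection (lci). We denote by $\Omega$ a local generator of the (relative) dualizing sheaf, and use it to identify vector fields with $2$-forms on the smooth locus.

\section{The locus of locally smoothable $3$-folds}\label{sec:dim}

\subsection{Statement of purpose}
We use linkage to replace a non-isolated singularity by an isolated one. This makes local smoothability a closed condition, whose codimension we then bound.

\subsection{Links}\label{sec:links}

Let $(X,p)\subset(\bA^n,0)$ be a Gorenstein canonical $3$-fold germ. A \emph{link} of $X$ is a complete intersection $Q=(f_1=\dots=f_{n-3}=0)$ containing $X$, whose residual scheme $X^\sharp$ is smooth away from $p$ and meets $\Sing X$ at most in $p$. We allow $X^\sharp$ to be empty. We need the following standard facts~\cite{PS,Buc}.
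\begin{enumerate}[(L1)]
\item $X^\sharp$ is Cohen--Macaulay. Over any local base, taking residuals is a bijection between flat deformations of $X\subset Q$ and flat deformations of $X^\sharp\subset Q$.
\item General $f_i$ give a link, because the general residual of an lci $3$-fold is smooth. For the same reason, suppose that one of two linked families over $\Delta$ has smooth general fibre. Then, for any $k>0$, adding to the $f_i$ general elements of $t^k$ times its ideal makes the general fibre of the other smooth as well.
\end{enumerate}
In particular $X$ is smoothable if and only if $X^\sharp$ is. Let $\Def X^\sharp\subset T^\sharp$ be the miniversal base, embedded in its tangent space.

Let $F^\sharp_l(x,z)$ generate the ideal of the miniversal family, and lift the $f_i$ to elements $f_i(x,z)$ of this ideal. Let $G$ be the module of matrices $g=(g_{il})$ over $\cO_{\bA^n,0}$. We denote by $X_{z,g}$ the residual of $X^\sharp_z$ in the complete intersection with equations $f_i+\sum_l g_{il}F^\sharp_l$.

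If $\cX$ is given by an arc $(z(t),g(t))$, then (L1) and versality show the following. Modulo trivial vectors and any power of $t$, every element of $N_\cX$ is induced by a derivation of $\cO_{\Def X^\sharp}$ along $z(t)$ together with a variation of $g$.

\begin{lem}\label{lem:colength}
If $\cX$ is linked to a smoothing $\cX^\sharp$ lying on the component $Z$ of $\Def X^\sharp$, then
\[
\length N_X/\Lambda_\cX=\codim(Z,T^\sharp)
\]
\end{lem}

\begin{proof}
Let $P_0$ be the module of first order embedded deformations of the pair $X\subset Q$, and let $P$ be the corresponding module for the family. The map $P_0\to N_X$ is onto with kernel $(I_X/I_Q)^{n-3}$, and similarly for $P\to N_\cX$. This kernel lifts to $P$ by flatness. Hence $N_X/\Lambda_\cX=\operatorname{coker}(P\to P_0)$. By (L1), the same cokernel equals $N_{X^\sharp}/\Lambda_{\cX^\sharp}$. Finally, by~\cite{GL}, the dimension of a smoothing component of an isolated singularity is the dimension of the image of $\Lambda$ in $T^1$.
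\end{proof}

\subsection{The lower bound}

Let $X\subset\PP$ be a Gorenstein canonical Fano $3$-fold, and $H$ the germ of the Hilbert scheme at $X$. Choose a link at each $p\in\Sigma$ and lift its equations to the universal family. By (L1) we obtain classifying maps $h_p\colon H\to\Def X^\sharp_p$. Given irreducible components $Z_p\subset\Def X^\sharp_p$, put
\begin{equation}\label{eq:W}
W=\bigcap_{p\in\Sigma}h_p^{-1}(Z_p)
\end{equation}
with its reduced structure.

\begin{pro}\label{pro:lower}
Every component of $W$ has dimension at least
\[
h^0(N_X)-h^1(N_X)-\sum_p\codim(Z_p,T^\sharp_p)
\]
\end{pro}

\begin{proof}
Embed $H$ in its tangent space $T=H^0(N_X)$, with ideal $J\subset\fm^2$. Extend $h_p$ to $\tilde h_p\colon T\to T^\sharp_p$. Let $J'\subset J$ be generated by the pullbacks of the ideals of the $\Def X^\sharp_p$. We claim that $J/J'$ is generated by $h^1(N_X)$ elements.

For $k\gg0$, consider the small extension
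\[
A'=\cO_T/(J'+\fm J+\fm^k)\longrightarrow A=\cO_T/(J+\fm^k)
\]
with kernel $I=J/(J'+\fm J)$. The universal family over $A$ lifts to $A'$ locally on $X$. Outside $\Sigma$ this holds because $X$ is lci. At $p\in\Sigma$ it follows from (L1), because $\tilde h_p$ lifts the residual family. So the obstruction to a global lift lies in $H^1(N_X)\otimes I$.

If $\dim I>h^1(N_X)$, a nonzero linear form on $I$ kills the obstruction. The family then lifts to a quotient $A''$ of $A'$ of length greater than that of $A$. The resulting map $\cO_H\to A''$ is onto, since it is onto on cotangent spaces, and it factors through $\cO_H/\fm^k=A$. This contradiction proves the claim.

Thus $W$ is cut out by $h^1(N_X)$ equations in $\bigcap\tilde h_p^{-1}(Z_p)$. The latter has codimension at most $\sum\codim(Z_p,T^\sharp_p)$, since $T$ and the $T^\sharp_p$ are smooth.
\end{proof}

\section{Logarithmic forms and tangent vectors}\label{sec:log}

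\subsection{Statement of purpose}
We define $\cK$, show that it contains the equisingular deformations, and show that its sections extend along every local smoothing. We rely on the following form of Steenbrink's vanishing theorem.

\begin{thm}[{\cite[Theorem 2.1.1, Corollary 2.1.2]{AMPW}}]\label{thm:vanishing}
Let $\pi\colon Y\to B$ be a projective morphism with $Y$ smooth, and let $\Gamma$ be a simple normal crossing divisor on $Y$. Let $A$ be a $\pi$-ample $\QQ$-divisor whose fractional part is supported on $\Gamma$. Then
\[
R^i\pi_*\Omega^j_Y(\log\Gamma)(\lceil A\rceil-\Gamma)=0\qquad\text{for } i+j>\dim Y
\]
\end{thm}

\subsection{The sheaf $\cK$}

Let $\rho\colon\tilde X\to X$ be a log resolution with reduced exceptional divisor $E$, and put
\[
\cF=\Omega^2_{\tilde X}(\log E)(-E)\otimes\rho^*L
\]
The complex $R\rho_*\cF$ does not depend on $\rho$. Outside $\Sigma$, where $X$ has quotient singularities, it equals $T_X$; see~\cite{Ste}.

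Let $p\in\Sigma$. Since $\cO_X$ has depth $3$ and $N_X$ is reflexive, $H^2_p(T_X)$ is the submodule of $\cT^1_X$ supported at $p$. Restriction to the punctured germ thus gives a map
\[
(R^1\rho_*\cF)_p\longrightarrow H^2_p(T_X)\subset\cT^1_{X,p}
\]
We denote its image by $V_p$. Let $\cK\subset N_X$ be the preimage of $\bigoplus_pV_p\subset\cT^1_X$.

\begin{lem}\label{lem:K}
\begin{enumerate}[(1)]
\item $H^i(X,\cK)=0$ for $i>0$. The element of $\bigoplus V_p$ defined by a class in $H^1(\tilde X,\cF)$ lifts to $H^0(\cK)$.
\item If $X$ is a general member of an irreducible subvariety $W$ of the Hilbert scheme, then $T_XW\subset H^0(\cK)$. More precisely, let $\rho$ be obtained by spreading out any given log resolution of the geometric generic fibre. Then the local classes of vectors in $T_XW$ come from $R^1\rho_*T_{\tilde X}(-\log E)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Theorem~\ref{thm:vanishing}, $R^2\rho_*\cF$, $H^2(\cF)$ and $H^3(\cF)$ vanish. The Leray spectral sequence gives $H^3(T_X)=0$ and an exact sequence
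\[
H^1(\tilde X,\cF)\to H^0(R^1\rho_*\cF)\to H^2(X,T_X)\to0
\]
in which the second map factors through $\bigoplus V_p$. The sheaf $\mathcal I=(T_\PP|_X)/T_X$ of trivial vectors has $H^i(\mathcal I)=H^{i+1}(T_X)$ for $i>0$. Now (1) follows from the sequence $0\to\mathcal I\to\cK\to\bigoplus V_p\to0$.

In (2), the resolution is simultaneous over an \'etale neighbourhood of a general point of $W$. So the Kodaira--Spencer classes come from
\begin{equation}\label{eq:Tlog}
T_{\tilde X}(-\log E)=\cF(-K_{\tilde X/X})
\end{equation}
This is a subsheaf of $\cF$ because $X$ is canonical.
\end{proof}

\subsection{Lifting along a smoothing}\label{sec:lifting}

Let $\cX\to\Delta$ be a smoothing of a germ $(X,p)$. Let $\pi\colon\cY\to\cX$ be a log resolution obtained by blowing up an ideal supported in $\Sing X$. Write $\Gamma=\sum\Gamma_i$ for the reduced central fibre and $\tilde X$ for the strict transform of $X$. On each $\Gamma_i$, let $\partial$ be the intersection with the other components.

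Let $\Omega^j_{\log}$ be the quotient of $\Omega^j_\cY(\log\Gamma)$ by the multiples of $dt/t$. It is locally free, and it restricts to $\Omega^j_{\Gamma_i}(\log\partial)$ on $\Gamma_i$. Its direct images are unchanged by further blow-ups inside the central fibre.

The total space $\cX$ is Cohen--Macaulay, and $\Sing X$ has codimension at least $3$ in it. Hence restriction gives a map
\[
H^1(\cY,\Omega^2_{\log})\longrightarrow H^1(\cX\smallsetminus\Sing X,\,T_{\cX/\Delta})=N_\cX/(\text{trivial vectors})
\]
It is compatible with reduction modulo $t$, because $\cT^1_{X,p}$ embeds in $H^1(X\smallsetminus\Sing X,T_X)$.

\begin{lem}\label{lem:lift}
\begin{enumerate}[(1)]
\item Every class in $H^1(\Gamma_i,\Omega^2_{\Gamma_i}(\log\partial)(-\partial))$ extends to a class in $H^1(\cY,\Omega^2_{\log})$ that restricts to zero on the other components. In particular $\cK_p\subset\Lambda_\cX$.
\item Let $D$ be a $\QQ$-divisor supported on $\Gamma$, with $-D$ nef over $\cX$. Assume that its coefficient is zero on $\tilde X$, and is not an integer on any other component. Then the map
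\[
H^1(\cY,\Omega^2_{\log}(-\lceil D\rceil))\to H^1(\tilde X,\Omega^2_{\tilde X}(\log\partial)(-\lceil D\rceil))
\]
is onto.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D=0$, or let $D$ be as in (2). Twist the exact sequence
\[
0\to\Omega^2_{\log}\to\Omega^3_\cY(\log\Gamma)\to\Omega^4_\cY(\log\Gamma)\to0
\]
by $-\Gamma-\lfloor D\rfloor$. Apply Theorem~\ref{thm:vanishing} with $A=-D-\varepsilon D'$, where $D'\geq0$ is supported on $\Gamma$ and $-D'$ is $\pi$-ample. It kills $H^1$ of the last term and $H^2$ of the middle term. Therefore
\[
H^2(\cY,\Omega^2_{\log}(-\Gamma-\lfloor D\rfloor))=0
\]
In (2), this sheaf is the kernel of restriction to $\tilde X$. In (1), it is the kernel of restriction to $\Gamma$, and extension by zero embeds $\Omega^2_{\Gamma_i}(\log\partial)(-\partial)$ in $\Omega^2_{\log}|_\Gamma$. The inclusion $\cK_p\subset\Lambda_\cX$ is the case $\Gamma_i=\tilde X$.
\end{proof}

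\subsection{Bounded vector fields are tangent to the limit}

Let $\cZ$ be an irreducible affine variety with coordinates $\zeta_i$ centred at a point $0$. Let $q=(q_1,\dots,q_m)$ be elements of $\cO(\cZ)[s^{\pm1}]$ that include all the $\zeta_i/s$. Let $\mathcal D\subset\bA^m\times\bA^1$ be the closure of the set of points $(q(\zeta,s),s)$. Let $D$ be an irreducible component of $\mathcal D\cap(s=0)$, with its reduced structure.

\begin{lem}\label{lem:tangent}
Fix a proper closed subset of $\cZ$. For general $d\in D$ there are an integer $e>0$ and an arc $\gamma\colon(\Delta,0)\to(\cZ,0)$, not contained in that subset, with the following properties. Here $s=t^e$.
\begin{enumerate}[(1)]
\item $q(\gamma(t),s)$ tends to $d$ as $t\to0$.
\item If $\xi\colon\cO(\cZ)\to\CC[[t]]$ is a derivation along $\gamma$ such that all the $\xi(q_i)$ lie in $\CC[[t]]$, then $\xi(q)|_{t=0}\in T_dD$.
\end{enumerate}
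\end{lem}

\begin{proof}
After a base change $s=t^e$ and normalization, the central fibre of $\mathcal D$ is generically reduced. A component $D'$ above $D$ is generically \'etale over $D$. So, at a general point of $D'$, the function $t$ and some of the $q_i$ are local coordinates. Take for $\gamma$ a general arc on which these $q_i$ are constant.

Regard $\xi$ as a derivation with $\xi(t)=0$. It takes regular values on the local coordinates. Hence it is a regular vector field along the arc, and its value at $t=0$ is tangent to $D'$.
\end{proof}

\section{Curves of singularities}\label{sec:curves}

\subsection{Statement of purpose}
We write $\chi(\Lambda/\cK)$ as a sum of terms attached to the singular curves and of local indices. We then prove that, for suitable local smoothings, the indices are nonnegative.

\subsection{The transverse singularity and the index}

Let $C\subset\Sing X$ be a curve, or a branch of a curve, with function field $K$ and local parameter $u$. The completion of $X$ at its generic point is a Du Val singularity $S$ over $K$. Let $R$ be its root system, with rank $r$, degrees $d_1,\dots,d_r$ and Coxeter number $h_C$. Recall that $d_j\geq2$ and $\sum d_j=r+|R^+|$. We can write $S$ as a weighted homogeneous hypersurface $f=0$ of degree $h_C$, with miniversal deformation
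\[
f+\sum_j\varphi_je_j=0\qquad\wt\varphi_j=d_j\qquad\wt e_j=h_C-d_j
\]
Put $\fc=T^1_S=\bigoplus Ke_j$.

Let $\fh$ be the second cohomology of the minimal resolution $\tilde S$. We recall the theory of simultaneous resolution~\cite{Slo}. Over $\overline K$, the periods of $\Omega/du$ identify the deformation space of $\tilde S$ with $\fh$. Blowing down is the quotient map $\bp\colon\fh\to\fc$ by the Weyl group. The discriminant is $\disc=\prod_{\alpha\in R}\alpha$.

The map $\det d\bp$ takes an integral generator of $\det\fh$ to $\prod_{\alpha>0}\alpha\cdot\mathrm{vol}$, where $\mathrm{vol}$ is a generator of $\det\fc$ defined up to sign. Taking into account the dependence on $\Omega/du$, we get a canonical isomorphism over $C\smallsetminus\Sigma$:
\begin{equation}\label{eq:det}
(\det\fc)^{\otimes2}\cong(\omega_C\otimes L)^{\otimes2(r+|R^+|)}\qquad \mathrm{vol}^2\mapsto(du/\Omega)^{2(r+|R^+|)}
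\end{equation}

Now fix $p\in\Sigma$. Let $b$ run over the branches of singular curves at $p$. Each has a normalized local ring $\cO_b$, with fraction field $K_b$ and uniformizer $u$. Fix a linear function $w$ that vanishes at $p$ and on no branch. We take $u$ to be a root of $w$, and we choose the coefficient fields $K_b$ to contain $w$. Put
\[
\fc_p=\bigoplus_b\fc_b\qquad\sL=\bigoplus_{b,j}\cO_be_j\qquad\ind\sL=-\sum_b\ord_u\frac{e_1\wedge\dots\wedge e_r}{\mathrm{vol}}
\]
Let $P\to\fc_p$ be a linear map with finite-dimensional kernel, whose image $P'$ is commensurable with $\sL$. We define
\[
\ind P=\ind\sL+\dim\ker(P\to\fc_p)+\dim\frac{P'}{P'\cap\sL}-\dim\frac{\sL}{P'\cap\sL}
\]
At an isolated singular point this is just $\dim P$.

Choose a smoothing at every $p\in\Sigma$, and let $\Lambda\subset N_X$ be the subsheaf of finite colength with the corresponding stalks. Outside $\Sigma$ we have $\Lambda/\cK=\cT^1_X$. Apply Riemann--Roch on the normalization of each singular curve $C$, of genus $g_C$. With \eqref{eq:det} it gives
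\begin{equation}\label{eq:RR}
\chi(\Lambda/\cK)=\sum_C\chi_C+\sum_{p\in\Sigma}\ind(\Lambda_p/\cK_p)
\end{equation}
where
\[
\chi_C=(r+|R^+|)(2g_C-2+L\cdot C)+r(1-g_C)
\]
Note that $\chi_C>0$ unless $g_C=0$ and $L\cdot C=1$.

\subsection{The index of a regular smoothing}

Let $\cX$ be a smoothing of $(X,p)$. At the generic point of each branch it has an equation $F=f+\sum\varphi_je_j$, with $\varphi_j\in K_b[[t]]$.

\begin{dfn}
The smoothing is \emph{regular} with respect to $s=t^e$ if, on every branch, $\varphi_j$ is divisible by $s^{d_j}$ and $\bar\varphi=(\varphi_j/s^{d_j})|_{t=0}$ has nonzero discriminant.
\end{dfn}

Assume that $\cX$ is regular. The surface $M=(f+\sum\bar\varphi_je_j=0)$ is then smooth over $K_b$. Over a sufficiently large extension $K'=K_b(u^{1/m})$, choose $\lambda_b\in\fh\otimes K'$ with $\bp(\lambda_b)=\bar\varphi$. This identifies $\fh$ with $H^2(M_{K'})$. For the resulting Galois action, $\lambda_b$ is invariant, and $d\bp_{\lambda_b}$ identifies the invariant part of $\fh\otimes K'$ with $\fc_b$. Put
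\[
B_b=\{\mu\in\fh\otimes K'\ :\ \mu\text{ is invariant and }\ord_u\mu>-1\}
\]

For $n\in N_\cX$, reduce $n(F)$ modulo the three transverse partial derivatives of $F$ to the form $\sum\delta_j(n)e_j$. Give $s$ weight one. Then $F$ and $\partial F/\partial u$ have weight at least $h_C$. Hence $\delta_j(n)\in K_b[[t]]$ is well defined modulo $s^{d_j}$, and modulo $s^{d_j}$ it vanishes on trivial vectors. It is the variation of $\varphi_j$ in the direction $n$.

\begin{lem}\label{lem:cartan}
\begin{enumerate}[(1)]
\item Every element of $\cK_p$ lifts to some $n\in N_\cX$ with $\delta_j(n)\equiv0$ modulo $ts^{d_j-1}$ on all branches.
\item Given $\mu_b\in B_b$ for all $b$, there is $n\in N_\cX$ such that on every branch
\[
\delta_j(n)\equiv s^{d_j-1}\,(d\bp_{\lambda_b}(\mu_b))_j\mod ts^{d_j-1}
\]
\end{enumerate}
\end{lem}

\begin{proof}
At the generic point of $b$, perform the weighted blow-up in which $t$ has weight $1/e$. The open part of its exceptional divisor is $M$. So we can choose $\cY$ as in \S\ref{sec:lifting}, such that $\pi^{-1}(p)$ is a divisor, and such that for each $b$ there is a component $\Gamma_b$ with $\Gamma_b\smallsetminus\partial=M$.

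Let $\eta\in H^1(\cY,\Omega^2_{\log})$, with associated normal vector $n$. The restriction of $\eta$ to the generic fibre $\overline M$ of $\Gamma_b$ is a class
\[
\beta_b(\eta)\wedge du\in H^1(\overline M,\Omega^1_{\overline M}(\log\partial))\wedge du
\]
and we view $\beta_b(\eta)$ as an invariant element of $\fh\otimes K'$. We claim that
\begin{equation}\label{eq:boundary}
\delta_j(n)\equiv s^{d_j-1}(d\bp_{\lambda_b}(\beta_b(\eta)))_j\mod ts^{d_j-1}
\end{equation}

This can be checked at the generic point of $b$, over $K'$, and on any log resolution. Since $\bp$ is \'etale at $\lambda_b$, we have $\varphi=\bp(s\lambda(t))$ with $\lambda(0)=\lambda_b$. We use the corresponding simultaneous resolution, which is smooth over $\Delta$. On it, $H^1(\Omega^2_{\log})$ is generated by the classes $c_1(\mathcal A)\wedge du$ of line bundles $\mathcal A$. For such a class, $\beta_b$ is the class $[\mathcal A]\in\fh$. As a first order deformation it moves the period point by $[\mathcal A]$, modulo $t$. Since $d\bp_j$ is homogeneous of degree $d_j-1$, we obtain \eqref{eq:boundary}.

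Part (1) now follows from Lemma~\ref{lem:lift}(1) for the component $\tilde X$, whose lifts have $\beta_b=0$. By the same lemma, for part (2) it is enough to realize every $\mu\in B_b$ by a class in $H^1(\Gamma_b,\Omega^2(\log\partial)(-\partial))$.

Let $\Gamma'$ be a log resolution of the base change of $\Gamma_b$ to $\cO'=\cO_b[u^{1/m}]$. Write its boundary as $\partial'=\partial_h+\partial_v$, the sum of a horizontal and a vertical part. The boundary of $\overline M_{K'}$ is a tree of rational curves on a rational surface, and $H^2_c(M_{K'},\QQ)=H^2(M_{K'},\QQ)$. Hence $\fh$ is spanned by the classes of line bundles $\mathcal A$ on $\Gamma'$ that are trivial on $\partial_h\smallsetminus\partial_v$. A trivialization lifts $c_1(\mathcal A)$ to $H^1(\Omega^1(\log\partial')(-\partial_h))$.

A regular $1$-form $\theta$ on $\Spec\cO'$ pulls back to a section of $\Omega^1(\log\partial')(-\partial_v)$. So $c_1(\mathcal A)\wedge\theta$ lies in $H^1(\Gamma',\Omega^2(\log\partial')(-\partial'))$. Apply the trace map to $\Gamma_b$, which is dual to the pullback of logarithmic $1$-forms. The resulting classes realize all Galois invariant elements of $\fh\otimes\Omega^1_{\cO'}$. These are precisely the forms $\mu\,du$ with $\mu\in B_b$.
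\end{proof}

\begin{lem}\label{lem:index}
For a regular smoothing,
\[
\ind(\Lambda_\cX/\cK_p)\geq-\sum_b\sum_{\alpha>0}\ord_u\alpha(\lambda_b)
\]
\end{lem}

\begin{proof}
For $k\leq1$, let $N^k\subset N_\cX$ consist of those $n$ for which $\delta_j(n)\in t^ks^{d_j-1}K_b[[t]]$ for all $b$ and $j$. Let $\Lambda^k$ be the image of $N^k$ in $\Lambda=\Lambda_\cX$. By Lemma~\ref{lem:cartan}(1) we have $\cK_p\subset\Lambda^1$. Also $\Lambda^1$ maps to zero in $\fc_p$. Hence $\ind(\Lambda/\cK_p)\geq\ind(\Lambda/\Lambda^1)$.

For $k\leq0$, the leading coefficients $(\delta_j/t^ks^{d_j-1})|_{t=0}$ embed $U_k=N^k/N^{k+1}$ in $\fc_p$. Multiplication by $t$ gives inclusions $U_{k-1}\subset U_k$. Since $N^k\cap tN_\cX=tN^{k-1}$, we have
\[
\Lambda^k/\Lambda^{k+1}=U_k/U_{k-1}
\]
Generically, $\Lambda^k$ spans the $e_j$ with $k+e(d_j-1)\leq0$, and $U_k$ spans those with $k+e(d_j-1)\geq0$. The displayed identification is the identity on the coordinates with $k+e(d_j-1)=0$. By additivity of the index, $\ind(\Lambda/\Lambda^1)=\ind U_0$.

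By Lemma~\ref{lem:cartan}(2), $U_0$ contains $\bigoplus_bd\bp_{\lambda_b}(B_b)$. Diagonalizing the Galois action on $\fh$ gives a basis of $B_b$ whose elements are constant vectors times powers $u^a$, with $-1<a\leq0$. So the determinant of this basis has order at most zero. The formula for $\det d\bp$ finishes the proof.
\end{proof}

\subsection{Choosing the smoothing}

\begin{pro}\label{pro:curves}
Let $Z$ be a smoothing component of $\Def X^\sharp$. There is a smoothing $\cX$ of $(X,p)$, linked to a smoothing on $Z$, with $\ind(\Lambda_\cX/\cK_p)\geq0$.
\end{pro}

\begin{proof}
By Lemma~\ref{lem:index}, it is enough to find a regular smoothing with $\ord_u\alpha(\lambda_b)\leq0$ for all $b$ and $\alpha$. We may assume that there is at least one branch. Let $h$ be the largest Coxeter number that occurs.

\smallskip\noindent\textsc{Step 1: terms of high order in $w$ are free.}
Consider the family $X_{z,g}$ of \S\ref{sec:links}, with $z\in Z$. Let $\varphi(z,g)\in\fc_p$ be its classifying map at the generic points of the branches, taken modulo terms of degree at least $h+2$ in $(z,g)$. By finite determinacy, we can take it to be a polynomial in $z$ and in a finite jet of $g$ along the branches.

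These jets form a finitely generated module over the henselian ring $\CC\langle w\rangle$, and the homogeneous parts of $\varphi$ come from multilinear maps over this ring. So there is a constant $c_0\geq0$ such that these maps take values in $w^{-c_0}\sL$. They take values in $w^{k-c_0}\sL$ if one argument is divisible by $w^k$.

The scheme $X^\sharp$ does not contain any branch. Hence the linear part $G\to\fc_p$ is generically onto, and it has a $\CC\langle w\rangle$-linear section $\epsilon\colon w^{c_1}\sL\to G$ for some $c_1\geq0$. Put $m_1=c_1+(h+1)(c_0+c_1)$. Solving order by order in $s$ loses at most a factor $w^{c_0+c_1}$ at each step. This gives:
\begin{enumerate}[(a)]
\item Modulo $s^{h+2}$, every element of $s\,w^{m_1}\sL[s]$ equals $\varphi(0,g)$ for some $g\in s\,\epsilon(w^{c_1}\sL)[s]$.
\item Along an arc with $(z,g)$ divisible by $s=t^e$, every element of $w^{m_1}\sL[t]$ is, modulo $s^{h+1}$, the derivative of $\varphi$ in a direction belonging to $\epsilon(w^{c_1}\sL)[t]$.
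\end{enumerate}

\smallskip\noindent\textsc{Step 2: a finite-dimensional family.}
Fix $\bar\varphi^0\in w^{m_1}\sL$, polynomial in $u$, with nonzero discriminant on every branch. For an integer $m\geq m_1$, split Laurent expansions as $v=v^-+v^+$, where $v^+$ collects the terms lying in $w^m\sL$. Choose $m$ so large that $(\bar\varphi^0)^+=0$ and, on every branch,
\begin{equation}\label{eq:tail}
\ord_u d\disc_{\bar\varphi}(v)>\ord_u\disc(\bar\varphi^0)\qquad\text{for all }\bar\varphi\in w^{-c_0}\sL\text{ and } v\in w^m\sL
\end{equation}

Let $G_0\subset G$ consist of the elements that induce trivial first order deformations of $X$. The kernel of $\cT^1_{X,p}\to\fc_p$ has finite length. So there is a finite-dimensional subspace $Y\subset G$, containing $\epsilon((w^{c_1}\sL)^-)$, such that
\[
G=Y+\epsilon(w^m\sL)+G_0
\]
Modulo degree $h+2$, there is a unique polynomial map $\psi\colon Z\times Y\to w^m\sL$ without constant term such that
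\[
\varphi\bigl(z,\,y+\epsilon\psi(z,y)\bigr)^+=0
\]
This is because the linear part of the equation in $\psi$ is the identity. Put $\cZ=Z\times Y$ and $g=y+\epsilon\psi(z,y)$. On $\cZ$, each $\varphi_j$ is a Laurent polynomial in $u$.

Apply Lemma~\ref{lem:tangent} with the following functions $q$: the coordinates of $(z,y)/s$, and the Laurent coefficients of the $\varphi_j/s^{d_j}$. By (a) and the uniqueness of $\psi$, some point of $\mathcal D\cap(s=0)$ has $\bar\varphi=\bar\varphi^0$. Let $D$ be a component through this point.

Take a general $d\in D$ and its arc $\gamma$, chosen so that $z(t)$ smooths $X^\sharp$. By (L2), after changing $g(t)$ by a multiple of a high power of $t$, the family $\cX=X_{z(t),g(t)}$ is a smoothing. It is regular, because the discriminants do not vanish identically on $D$.

\smallskip\noindent\textsc{Step 3: tangent vectors to $D$.}
Let $\mu=(\mu_b)\in\bigoplus B_b$. We claim that some vector in $T_dD$ moves $\bar\varphi$ by $(d\bp_\lambda(\mu))^-$.

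Take $n$ as in Lemma~\ref{lem:cartan}(2). We use \S\ref{sec:links}, the choice of $Y$, and induction on the power of $t$. They show that, modulo $s^{h+1}$ and trivial vectors, $n$ is induced by a direction $(\dot z,\dot y+\epsilon\dot\psi)$ with $\dot y\in Y[t]$ and $\dot\psi\in w^m\sL[t]$. The derivation $\dot z$ is tangent to $Z$, because $\Def X^\sharp$ is smooth at the generic point of $z(t)$.

Let $\dot\varphi$ be the derivative of $\varphi$ in this direction, so that $\dot\varphi_j\equiv\delta_j(n)$ modulo $s^{d_j}$. By (b), we can alter $\dot y$ and $\dot\psi$ so as to replace $\dot\varphi$ by $\dot\varphi^-$. The equation $\dot\varphi^+=0$ determines $\dot\psi$ from $(\dot z,\dot y)$. So now $\dot\psi\equiv d\psi(\dot z,\dot y)$ modulo $s^{h+1}$.

Thus the vector field $\xi=s\cdot(\dot z,\dot y)$ along $\gamma$ satisfies
\[
\xi(\varphi_j/s^{d_j})\equiv(d\bp_\lambda(\mu))_j^-\mod t
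\]
It also takes regular values on $(z,y)/s$. The claim follows from Lemma~\ref{lem:tangent}.

\smallskip\noindent\textsc{Step 4: conclusion.}
Fix a branch, and let $k$ be the order of $\disc(\bar\varphi)$ at the general point of $D$. Then $k\leq\ord_u\disc(\bar\varphi^0)$. The coefficients of $u^i$ with $i<k$ in the discriminant vanish on $D$, so their derivatives vanish on $T_dD$. By Step 3 and \eqref{eq:tail}, the logarithmic derivative
\[
\sum_{\alpha\in R}\frac{\alpha(\mu)}{\alpha(\lambda_b)}
\]
has order at least zero for every $\mu\in B_b$.

Suppose that the set $R'$ of roots with $\ord_u\alpha(\lambda_b)>0$ is not empty. It is Galois invariant. Let $\lambda'$ be the orthogonal projection of $\lambda_b$ to the span of the corresponding coroots. Then $\lambda'$ is invariant and has positive order, so $\mu=\lambda'/u$ lies in $B_b$. In the sum above, each root of $R'$ contributes $1/u$, and every other root contributes a term of order greater than $-1$. So the sum has a pole, a contradiction.
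\end{proof}

\section{Isolated singularities}\label{sec:points}

\subsection{Statement of purpose}
When there are no singular curves, \eqref{eq:RR} gives only $\chi(\Lambda/\cK)\geq0$. The next statement will exclude equality. Its hypotheses are in force throughout the section.

\begin{pro}\label{pro:points}
Let $X$ be a general member of an irreducible subvariety $W$ of the Hilbert scheme. Assume that $\Sing X$ is finite, that $|L|$ is free, and that $T_XW=H^0(\cK)$. If $p$ is a singular point that is not compound Du Val, then every smoothing component $Z$ of $\Def(X,p)$ satisfies $\dim Z>\dim V_p$.
\end{pro}

\subsection{A system of weights}

A general hyperplane section through $p$ is not Du Val. By adjunction, the log canonical threshold of $\fm_p$ is therefore at most one. This threshold is computed by a Koll\'ar component, that is, by the exceptional divisor $E_0$ of a plt blow-up of $p$; see~\cite{Xu,LX}. If $A$ is the log discrepancy of $E_0$, we get $\ord_{E_0}\fm_p\geq A$. Since $X$ is general, we may assume that $E_0$ is obtained by spreading out from the geometric generic fibre.

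We recall some properties of Koll\'ar components~\cite{LX}. The graded ring $R_0$ of $\ord_{E_0}$ is a finitely generated, normal, Cohen--Macaulay domain. The Rees construction, with parameter $\tau$, degenerates $(X,p)$ to $X_0=\Spec R_0$. The relative canonical sheaf of this degeneration is generated by $\tau^{-A}\Omega$.

Choose coordinates $x_1,\dots,x_n$ at $p$ whose initial forms generate $R_0$. Their weights satisfy
\begin{equation}\label{eq:weights}
w_k=\ord_{E_0}x_k\geq A
\end{equation}
Choose equations $f_j$ of $X$, of weights $a_j$, whose initial forms generate the ideal of $X_0$. On a log resolution dominating the plt blow-up, let $\Theta$ be the pullback of $E_0$. Its coefficient along a prime divisor is the minimum of the numbers $\ord(x_k)/w_k$.

\begin{lem}\label{lem:weight}
Let $c$ be rational with $0<c<A$. On a suitable log resolution of the germ, every element of $V_p$ comes from $H^1(\Omega^2(\log E)(-\lceil c\Theta\rceil))$.
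\end{lem}

\begin{proof}
Let $\mathfrak b\subset\fm_p$ be the base ideal of the sections of $L$ that vanish at $p$. It has finite cosupport, because $L$ is ample and free. Take a log resolution $\rho$ that dominates the plt blow-up and satisfies $\mathfrak b\cO_{\tilde X}=\cO(-B)$. Then $\rho^*L-B$ is nef, and $B\geq A\Theta$ by \eqref{eq:weights}.

Put $\cF'=\cF(-\lfloor(c/A)B\rfloor)$. Since $c/A<1$, the divisor $\rho^*L-(c/A)B$ becomes ample after subtracting a small effective exceptional divisor. So $H^2(\tilde X,\cF')=0$ by Theorem~\ref{thm:vanishing}, and $H^1(\cF)\to H^1(\cF/\cF')$ is onto.

The sheaf $\cF/\cF'$ is supported over finitely many points. It follows that every local class in $(R^1\rho_*\cF)_p$ is the sum of a class from $(R^1\rho_*\cF')_p$ and the restriction of a global class. The first summand has the required form, since $E+\lfloor(c/A)B\rfloor\geq\lceil c\Theta\rceil$.

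By Lemma~\ref{lem:K}(1), the image of the second summand in $V_p$ comes from $H^0(\cK)=T_XW$. By Lemma~\ref{lem:K}(2) and \eqref{eq:Tlog}, it therefore comes from $\Omega^2(\log E)(-E-K_{\tilde X/X})$. Finally $E+K_{\tilde X/X}\geq A\Theta$, because the plt blow-up with boundary $E_0$ is log canonical.
\end{proof}

\subsection{Lifting with weights}

\begin{lem}\label{lem:rees}
Let $\cX\subset\bA^n\times\Delta$ be a flat deformation of $(X,p)$, with equations $F_j$ lifting the $f_j$. Give $t$ weight $1/\omega$, where $\omega>0$ is rational. Assume that all terms of $F_j-f_j$ have weight greater than $a_j$.
\begin{enumerate}[(1)]
\item Each function $(dx_i\wedge dx_k\wedge dx_l)/\Omega$ on $\cX$ has a representative of weight at least $2A$.
\item If $\cX$ is a smoothing and $c<A$, then every $v\in V_p$ lifts to some $n\in N_\cX$ such that each $n(F_j)$ has a representative of weight at least $a_j+c-A$.
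\end{enumerate}
\end{lem}

\begin{proof}
The associated graded ring of $\cO_\cX$ is a $4$-dimensional quotient of the domain $R_0[t]$, so it equals $R_0[t]$. For a sufficiently divisible integer $\nu$, form the Rees space $\cR$, with coordinates
\[
\tau\qquad\tilde x_k=x_k/\tau^{\nu w_k}\qquad\sigma=t/\tau^{\nu/\omega}
\]
It is normal, Cohen--Macaulay and flat over $\bA^2_{\sigma,\tau}$. Its divisor $\tau=0$ is $X_0\times\bA^1$, which is irreducible. So the relative canonical sheaf is generated by $\Omega$ times a power of $\tau$. Restricting to $\sigma=0$ shows that the generator is $\tau^{-\nu A}\Omega$. The forms $d\tilde x_i\wedge d\tilde x_k\wedge d\tilde x_l$ are regular multiples of it. Together with \eqref{eq:weights}, this proves (1).

For (2), choose $\cY$ as in \S\ref{sec:lifting}, dominating the weighted blow-up of $\cX$. Let $\Theta_\cY$ be the $\QQ$-divisor whose coefficients are $\min\{\ord(x_k)/w_k,\ \omega\ord(t)\}$. Then $-\Theta_\cY$ is nef over $\cX$, and $\Theta_\cY$ restricts to $\Theta$ on $\tilde X$. We may assume that $\tilde X$ dominates the resolution of Lemma~\ref{lem:weight}, which can be chosen independently of $c$.

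After increasing $c$, we may also assume that $c$ is positive and rational, and that no nonzero coefficient of $c\Theta_\cY$ is an integer. By Lemmas~\ref{lem:weight} and~\ref{lem:lift}(2), $v$ lifts to a class
\[
\eta\in H^1(\cY,\Omega^2_{\log}(-\lceil c\Theta_\cY\rceil))
\]

Take $\nu$ with $\nu c$ an integer. Let $\cR^\circ$ be the smooth locus of $\cR\to\bA^2$. Its complement has codimension at least $3$. On $\cR^\circ$ the $\tilde x_k$ have no common zero. So, on a log resolution of the rational map $\cR^\circ\dashrightarrow\cY$, the divisor $\Theta_\cY$ pulls back to the divisor of $\tau^\nu$.

Hence $\tau^{-\nu c}\eta$ pulls back to a class in $H^1$ of the sheaf of logarithmic $2$-forms modulo $dt/t$. This cohomology is unchanged by blow-ups inside the normal crossing divisor $\sigma\tau=0$, so the class descends to $\cR^\circ$. Project it to $\Omega^2_{\cR^\circ/\bA^2}$ and divide by $\tau^{-\nu A}\Omega$. We find that $\tau^{\nu(A-c)}\eta$, viewed as a class with values in vector fields, extends to $H^1(\cR^\circ,T_{\cR/\bA^2})$.

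By depth, $H^1(\cR^\circ,\cO)=0$. So the extended class is the coboundary of a section of the normal sheaf of $\cR$, which we may take to be homogeneous. This section has the form $\tau^{\nu(A-c)}n$, where $n\in N_\cX$ represents $\eta$. Its value on the equation $F_j/\tau^{\nu a_j}$ of $\cR$ is regular. This is the assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:points}}

Let $F(x,z)$ be the vector of equations of the miniversal family over $Z$, lifting $(f_j)$. Let $\theta$ be a vector and $M$ a matrix of polynomials in $x$, of degree at most $\max a_j$. Over the space $\cZ$ of triples $\zeta=(z,\theta,M)$, consider the flat family with equations
\[
(1+M)\,F(x+\theta(x),z)=\Bigl(\sum_IF_{jI}(\zeta)\,x^I\Bigr)_j
\]
Call the coefficient $F_{jI}$ \emph{low} if $\wt x^I<a_j$. There are finitely many low coefficients, and they vanish at $\zeta=0$.

Let $Z'\subsetneq Z$ be the locus of singular fibres. Consider an arc through $0\in\cZ$ on which all low coefficients vanish. Its fibres contain $x=0$, and Lemma~\ref{lem:rees}(1) applies to it for every $\omega$. Letting $\omega\to\infty$, we see that all the forms $dx_i\wedge dx_k\wedge dx_l$ vanish at $x=0$ on every fibre. So the fibres are singular, and the arc maps into $Z'$.

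Choose functions $g_l$ in the ideal of $Z'$ whose initial forms, of degrees $k_l$, define the tangent cone of $Z'$. By the Nullstellensatz, there is an $m$ such that, near $0\in\cZ$, all the $g_l^m$ lie in the ideal of the low coefficients. Fix an integer $\omega_0>m\max k_l$.

Apply Lemma~\ref{lem:tangent} with the following functions $q$: the coordinates of $\zeta/s$, and the quotients
\[
F_{jI}/s^{\omega_0(a_j-\wt x^I)}
\]
for all low $F_{jI}$. The constant arc shows that $\mathcal D\cap(s=0)$ is not empty. Let $D$ be a component, $d\in D$ a general point, and $\gamma$ its arc. We take $\gamma$ to be a smoothing. Along $\gamma$ we have $\ord_sg_l\geq\omega_0/m>k_l$. So the coordinates $\tilde z=z/s$ map $D$ into the tangent cone of $Z'$, and
\begin{equation}\label{eq:small}
\dim\tilde z(D)<\dim Z
\end{equation}

On the other hand, Lemma~\ref{lem:rees} applies to $\gamma$ for every $\omega<e\omega_0$. Let $v\in V_p$, and take $n$ as in part (2) of that lemma. The coefficient of a low monomial $x^I$ in $n(F_j)$ has order in $t$ at least $\omega(a_j-\wt x^I+c-A)$. This order is an integer. So, if $\omega$ is close to $e\omega_0$ and $c$ is close to $A$, it is at least $e\omega_0(a_j-\wt x^I)$.

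By versality, these variations of the $F_j$ are induced by a derivation $\dot z$, a change of coordinates and a change of equations. Here $\dot z$ is tangent to $Z$, and $\dot z(0)=v$. Truncating the last two in degree $\max a_j$ does not affect the low coefficients.

We obtain a vector field $\xi$ along $\gamma$ such that $s\xi$ takes regular values on all the $q_i$, and $s\xi(\tilde z)|_{t=0}=v$. By Lemma~\ref{lem:tangent}, the image of $T_dD$ under the differential of $\tilde z$ contains $V_p$. As $d$ is general, $\dim\tilde z(D)\geq\dim V_p$. Together with \eqref{eq:small}, this proves the proposition.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

A smoothing of $X$ smooths all its germs. Conversely, if $X$ is locally smoothable then, by (L2), every $\Def X^\sharp_p$ has a smoothing component. So Theorem~\ref{thm:main} follows from the next statement.

\begin{thm}\label{thm:precise}
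Let $X$ be a Gorenstein canonical Fano $3$-fold such that $|-K_X|$ is free and $\Sing X$ contains no line. For each $p\in\Sigma$, choose a link and a smoothing component $Z_p\subset\Def X^\sharp_p$. Then the general member of every irreducible component of the locus $W$ of \eqref{eq:W} is smooth.
\end{thm}

\begin{proof}
\textsc{Step 1: passing to a general member.}
Let $X_1$ be a general member of a component of $W$. It is a Gorenstein canonical Fano $3$-fold with free anticanonical system, since these conditions are open. Its singular locus contains no line, since such lines would specialize to a line in $\Sing X$.

The links of $X$ deform to links of $X_1$ at all points close to $\Sigma$. At the remaining points $X_1$ is lci, and we use links with empty residual. By openness of versality, the germ of $\Def X^\sharp_p$ at $h_p(X_1)$ is smooth over the product of the miniversal bases of the singular points of the deformed residual. So the germ of $Z_p$ there contains the preimage of a product of smoothing components. Hence the germ of $W$ at $X_1$ contains a locus of the form \eqref{eq:W} for $X_1$, defined by smoothing components.

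From now on we write $X$ for $X_1$, and we write $\Sigma$ and $Z_p$ for these new data.

\smallskip\noindent\textsc{Step 2: the two estimates.}
At each $p\in\Sigma$ choose a smoothing as in Proposition~\ref{pro:curves}. Let $\Lambda\subset N_X$ be the resulting subsheaf. By Lemma~\ref{lem:K}(1), $H^2(N_X)=H^3(N_X)=0$, because $N_X/\cK$ is supported in dimension at most one. Combining Lemma~\ref{lem:K}, Proposition~\ref{pro:lower} and Lemma~\ref{lem:colength}, we obtain
\[
h^0(\cK)\ \geq\ \dim_XW\ \geq\ \chi(\Lambda)\ =\ h^0(\cK)+\chi(\Lambda/\cK)
\]
In \eqref{eq:RR}, all the indices are nonnegative, and all the $\chi_C$ are positive because there are no lines. It follows that $X$ has no singular curves, that $\Lambda=\cK$, and that $T_XW=H^0(\cK)$.

\smallskip\noindent\textsc{Step 3: the isolated points.}
Let $p$ be a singular point. Let $Z$ be the component of $\Def(X,p)$ that contains the chosen smoothing. Since $\Lambda_p=\cK_p$, the formula of~\cite{GL} gives $\dim Z=\dim V_p$. By Proposition~\ref{pro:points}, the point $p$ is compound Du Val.

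So $X$ is Gorenstein terminal, and in particular lci. Then $\Lambda=N_X$, so $\dim_XW=h^0(N_X)$, and $W$ is the whole Hilbert scheme near $X$. Every Gorenstein terminal Fano $3$-fold is smoothable~\cite[Theorem 11]{Nam}. Since $X$ is a general member of $W$, it is smooth.
\end{proof}

\begin{thebibliography}{AMPW}

\bibitem[AMPW]{AMPW} D.~Arapura, K.~Matsuki, D.~Patel and J.~W{\l}odarczyk, \emph{A Kawamata--Viehweg type formulation of the logarithmic Akizuki--Nakano vanishing theorem}, arXiv:1806.01137.

\bibitem[Buc]{Buc} R.-O.~Buchweitz, \emph{Contributions \`a la th\'eorie des singularit\'es}, Th\`ese, Universit\'e Paris VII, 1981.

\bibitem[CFP]{CFP} A.~Corti, M.~Filip and A.~Petracci, \emph{Mirror symmetry and smoothing Gorenstein toric affine 3-folds}, in: Facets of Algebraic Geometry I, Cambridge Univ. Press, 2022.

\bibitem[CHP]{CHP} A.~Corti, P.~Hacking and A.~Petracci, \emph{Smoothing Gorenstein toric Fano 3-folds}, arXiv preprint, December 2024.

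\bibitem[Elk]{Elk} R.~Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ec. Norm. Sup. 6 (1973).

\bibitem[FL]{FL} R.~Friedman and R.~Laza, \emph{Deformations of singular Fano and Calabi--Yau varieties}, arXiv preprint, 2022.

\bibitem[GL]{GL} G.-M.~Greuel and E.~Looijenga, \emph{The dimension of smoothing components}, Duke Math. J. 52 (1985).

\bibitem[Gro]{Gro} M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. 308 (1997).

\bibitem[HP]{HP} P.~Hacking and Yu.~Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010).

\bibitem[LX]{LX} C.~Li and C.~Xu, \emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22 (2020).

\bibitem[Nam]{Nam} Y.~Namikawa, \emph{Smoothing Fano 3-folds}, J. Algebraic Geom. 6 (1997).

\bibitem[NS]{NS} Y.~Namikawa and J.~Steenbrink, \emph{Global smoothing of Calabi--Yau threefolds}, Invent. Math. 122 (1995).

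\bibitem[PS]{PS} C.~Peskine and L.~Szpiro, \emph{Liaison des vari\'et\'es alg\'ebriques I}, Invent. Math. 26 (1974).

\bibitem[Pet]{Pet} A.~Petracci, \emph{Some examples of non-smoothable Gorenstein Fano toric threefolds}, Math. Z. 295 (2020).

\bibitem[Rei]{Rei} M.~Reid, \emph{Canonical 3-folds}, in: Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers, 1980.

\bibitem[Slo]{Slo} P.~Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, 1980; and \emph{Four lectures on simple groups and singularities}, Utrecht, 1980.

\bibitem[Ste]{Ste} J.~Steenbrink, \emph{Vanishing theorems on singular spaces}, Ast\'erisque 130 (1985).

\bibitem[Sze]{Sze} B.~Szendr\H{o}i, \emph{Artin group actions on derived categories of threefolds}, J. Reine Angew. Math. 572 (2004).

\bibitem[Ten]{Ten} A.~Tenie, \emph{Global smoothing of singular Fano and Calabi--Yau varieties}, arXiv:2602.07615.

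\bibitem[Wah]{Wah} J.~Wahl, \emph{Smoothings of normal surface singularities}, Topology 20 (1981).

\bibitem[Xu]{Xu} C.~Xu, \emph{Finiteness of algebraic fundamental groups}, Compos. Math. 150 (2014).

\end{thebibliography}

\end{document}
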